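\documentclass[reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\sign}{sign}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}

\title[Uniform BV bounds with physical viscosity]{Uniform $BV$ bounds and $L^1$ stability for the barotropic Navier--Stokes equations with vanishing viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper concerns the inviscid limit of the one-dimensional barotropic Navier--Stokes equations for data of small total variation. We prove that the total variation of the viscous solutions, and the $L^1$ Lipschitz constant of the solution map, are bounded uniformly in time and in the viscosity. The pressure and viscosity laws are general, and the data may be discontinuous. For this system, the estimates of Bianchini and Bressan are thus extended from artificial to physical viscosity. The proof rests on a splitting of the flow into forward and backward waves, resembling follow-the-leader dynamics with distributed reaction time, and on two quadratic interaction estimates.
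\end{abstract}

\maketitle

\section{Introduction}

\subsection{Viscous vs inviscid modelling: the example of gas dynamics}

Let $x$ be the mass coordinate, which labels the particles of a barotropic fluid. The specific volume $v$ and the velocity $u$ obey the Navier--Stokes equations
\begin{equation}\label{NS}
v_t-u_x=0,\qquad u_t+p(v)_x=\varepsilon\bigl(\nu(v)u_x\bigr)_x .
\end{equation}
Here $p$ is a decreasing pressure law, and a constant dynamic viscosity corresponds to $\nu(v)=1/v$. Setting $\varepsilon=0$ gives the Euler equations
\begin{equation}\label{Euler}
v_t-u_x=0,\qquad u_t+p(v)_x=0 .
\end{equation}
The well-posedness theory of \eqref{Euler} in the presence of shocks is set in the class of functions with small total variation \cite{Glimm,BressanBook}. Its two basic estimates are a bound on the total variation and Lipschitz dependence on the data in $L^1$. Since \eqref{Euler} is meant to describe a slightly viscous fluid, one expects both estimates to hold for \eqref{NS}, uniformly in $\varepsilon$. This is a long-standing open problem, see \cite{BB,BressanSurvey,CKV}, and it is the problem we solve.

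\subsection{The follow-the-leader mechanism}

Our method has an analogue in traffic flow. In the follow-the-leader approximation of a scalar conservation law \cite{DFR}, the velocities of the particles satisfy $\dot u_i=\lambda_i(u_{i+1}-u_i)$ with $\lambda_i\ge0$. Each particle therefore averages the past velocities of \emph{one} of its neighbours, and this cannot increase the variation. Di Francesco and Stivaletta \cite{DFS} carried this mechanism over to fluxes with a variable coefficient of either sign. They choose the neighbour according to the direction of motion and differentiate the total variation. The follow-the-leader terms then have a good sign, and only the terms containing derivatives of the coefficient need an estimate.

In a gas each particle feels both neighbours, but a one-sided structure is still present. Linearizing \eqref{NS} at a constant state, with $\varepsilon=1$ and $c^2=-p'$, we find $u_{tt}=(c^2+\nu\partial_t)u_{xx}$, that is
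\[
(\partial_x+\partial_t\bar K)(\partial_x-\partial_t\bar K)u=0,\qquad \bar K=(c^2+\nu\partial_t)^{-1/2}.
\]
The operator $\bar K$ is the convolution in time with the decreasing function $\bar K(y)=(\pi\nu y)^{-1/2}e^{-c^2y/\nu}$, $y>0$. The two factors give the equations
\begin{equation}\label{delay}
\pm u_x(t,x)=\int_0^\infty|\bar K'(y)|\,\bigl(u(t-y,x)-u(t,x)\bigr)\,dy .
\end{equation}
They say that a particle repeats the velocity of its left, respectively right, neighbour after a random delay. They are a forward and a backward follow-the-leader law, with the label $x$ as evolution variable. The positivity behind \eqref{delay} is classical in linear viscoelasticity with constant coefficients \cite{Pruss}. We show that it persists for the nonlinear system, so that each factor has a part with a good sign and a remainder due to the variable coefficients, much as in \cite{DFS}.

\subsection{A literature review on vanishing viscosity limits for systems}

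Bianchini and Bressan \cite{BB} proved uniform $BV$ bounds, $L^1$ stability and convergence for strictly hyperbolic systems with the artificial viscosity $\varepsilon w_{xx}$. They decompose the gradient along travelling waves by means of a centre manifold, and control the interactions by several Lyapunov functionals. The method was extended to the semidiscrete upwind scheme and to the Jin--Xin relaxation \cite{Bia1,Bia2}, and to certain systems whose viscosity matrix is invertible and commutes with the Jacobian of the flux \cite{HJ}. The viscosity matrix of \eqref{NS} has neither of these properties.

For physical viscosity, the inviscid limit near shocks was studied in \cite{HL,GMWZ,KV}, among others. Chen and Perepelitsa \cite{CP} obtained convergence of a subsequence for large data by compensated compactness. Two results are closest to ours. Chen, Kang and Vasseur \cite{CKV} proved that small $BV$ solutions of the isentropic Euler equations are inviscid limits of Navier--Stokes solutions. They use weighted relative entropies, which do not control the variation of the viscous solutions. Liu and Yu \cite{LY} constructed global $BV$ solutions for fixed viscosity and for data close to a constant in $BV\cap L^1$. After rescaling, their smallness condition in $L^1$ degenerates as $\varepsilon\to0$. To our knowledge, neither a $BV$ bound nor an $L^1$ stability estimate uniform in $\varepsilon$ was known for general data of small variation.

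\subsection{Our result: the case with physical viscosity}

Write $w=(v,u)$. For all data of small total variation, and all $t,\varepsilon>0$, we prove that
\[
\TV[w^\varepsilon(t)]\le C\,\TV[w_0],\qquad
\|w^\varepsilon(t)-\widetilde w^\varepsilon(t)\|_{L^1}\le C\|w_0-\widetilde w_0\|_{L^1}.
\]
No convexity of $p$ is required, and the data need not be prepared. The main steps are:
\begin{itemize}
\item an explicit formula for $K=(c^2(v)+\partial_t\circ\nu(v))^{-1/2}$ along each particle path, and an $L^1$ maximum principle for the operators $\partial_x\pm\partial_tK$;
\item two interaction estimates, for waves with opposite directions and with the same direction;
\item an exact splitting of every solution of the linearized equations into two waves, whose source terms are controlled by these estimates.
\end{itemize}
The interaction estimates are nonlocal counterparts of the transversal and area estimates of \cite{BB}, which go back to Glimm's potential \cite{Glimm}. We also take from \cite{BB} the idea that the sources should vanish on travelling waves, and the use of the linearized equations to prove stability. The operator $K$ replaces the centre manifold.

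In Section \ref{sec:setting} we introduce $K$ and prove the maximum principles. Section \ref{sec:BV} contains the interaction estimates and the uniform bounds. The main result, Theorem \ref{thm:main}, is stated and proved in Section \ref{sec:main}.

\section{Setting of the problem and maximum principles}\label{sec:setting}

We fix a state $\bar w=(\bar v,\bar u)$ and consider \eqref{NS} for $t>0$, $x\in\R$, with $w(0,\cdot)=w_0$. We assume:
\begin{itemize}
\item[(P)] $p$ is smooth near $\bar v$ and $p'(\bar v)<0$;
\item[(N)] $\nu$ is smooth near $\bar v$ and $\bar\nu:=\nu(\bar v)>0$;
\item[(I)] $w_0(-\infty)=\bar w$ and $\TV[w_0]:=\TV[v_0]+\TV[u_0]\le\delta$.
\end{itemize}
We set $c^2=-p'$, $\alpha=c^2/\nu$ and $\beta=\alpha(\bar v)/4$. Functions of $v$ are evaluated along the solution, so that $\nu_t=\nu'(v)u_x$. The letter $C$ denotes constants depending only on $p,\nu,\bar w$. The scaling $(t,x)\mapsto(t/\varepsilon,x/\varepsilon)$ preserves both estimates we are after. Hence we take $\varepsilon=1$ until Proposition \ref{prop:time}.

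Let $\X_T$ be the space of smooth functions on $[0,T]\times\R$ that are integrable together with all their derivatives. Such functions are bounded and vanish as $|x|\to\infty$. Let $\X_T^0$ be the subspace of those that vanish for $t$ near $0$. A datum is called \emph{regular} if it is smooth and its derivatives of positive order belong to $L^1(\R)$. Every mollified $BV$ function is regular.

We use the standard local theory. A regular datum gives a unique smooth solution with first derivatives in $\X_T$, for some $T>0$. It depends smoothly on parameters, and it can be continued as long as $w$ stays near $\bar w$ and $u_x$ stays bounded. Indeed, with Kanel's variable $\omega=\nu v_x-u$ \cite{Kanel}, the system becomes
\[
v_t=u_x,\qquad \omega_t=-\alpha(\omega+u),\qquad u_t=\nu u_{xx}+\nu^{-1}(c^2+\nu'u_x)(\omega+u).
\]
This is a scalar parabolic equation coupled with two ODEs, to which the Schauder and Gaussian estimates \cite{Friedman} apply without loss of derivatives.

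From now on $w$ is such a solution, and we make the a priori assumption
\begin{itemize}
\item[(H)] $|w-\bar w|\le\delta_1$ on $[0,T]\times\R$.
\end{itemize}
The small number $\delta_1$ is fixed first, and $\delta\ll\delta_1$ afterwards. Assumption (H) is removed in Proposition \ref{prop:BV}. Its first consequence is a pointwise bound on $u_x$, for which we need the following lemma.

\begin{lem}[A parabolic estimate]\label{lem:par}
Let $0<r\le1$. Let $y,\tilde\nu$ be smooth on $[t-r^2,t]\times\R$ and bounded with all derivatives, with $\bar\nu/2\le\tilde\nu\le2\bar\nu$. Put $F=y_t-\tilde\nu y_{xx}$. If every interval $I$ with $|I|\le1$ contains a point where $|y(t,\cdot)|\le A/|I|$, then
\[
\|y(t)\|_\infty\le\frac14\|y(t-r^2)\|_\infty+\frac{CA}{r}+2\int_{t-r^2}^t\|F(s)\|_\infty\,ds .
\]
\end{lem}
\begin{proof}
Let $y_1$ be the bounded solution of the homogeneous equation that equals $y$ at time $t-r^2$. By the maximum principle, $|y-y_1|\le\int\|F\|_\infty ds$. The Krylov--Safonov estimate \cite{KS} gives
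\[
|y_1(t,x)-y_1(t,x')|\le C\bigl(|x-x'|/r\bigr)^\mu\|y(t-r^2)\|_\infty ,
\]
with $C,\mu>0$ depending only on $\bar\nu$. Fix $\lambda\le1$ with $C\lambda^\mu\le1/4$, and compare $y(t,x)$ with a value $|y(t,x')|\le A/(\lambda r)$ taken at distance at most $\lambda r$.
\end{proof}

\begin{lem}[Bound on the strain rate]\label{lem:ux}
Assume (P), (N) and (H). Then $|u_x|\le C\delta_1(1+t^{-1/2})$ on $(0,T]\times\R$. In particular $|v(t,x)-v(s,x)|\le C|t-s|^{1/2}$.
\end{lem}
\begin{proof}
The function $y=p(v)-p(\bar v)-\nu u_x$ satisfies $u_t=-y_x$, hence
\[
y_t-\nu y_{xx}=-c^2u_x-\nu'u_x^2=:F,\qquad |F|\le C(\delta_1+|y|+y^2).
\]
By the mean value theorem for $u$, Lemma \ref{lem:par} applies with $A=C\delta_1$. Let $M(T')=\sup_{t\le T'}\min\{\sqrt t,1\}\|y(t)\|_\infty$. Taking $r^2=\min\{t/2,r_0^2\}$ with $r_0\le1$, we obtain
\[
M\le\frac{\sqrt2}{4}M+\frac{C\delta_1}{r_0}+Cr_0(\delta_1+M+M^2).
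\]
For a small fixed $r_0$ this gives $M\le C\delta_1+M^2$. Since $M$ is continuous and $M(0)=0$, we get $M\le2C\delta_1$ for small $\delta_1$. The last assertion follows from $v_t=u_x$ and (H).
\end{proof}

We now fix a particle $x$, which we often omit from the notation, and introduce operators acting on functions of time. We extend $v$ by $v(t,x)=v(T,x)$ for $t>T$, and set
\[
\tau(t)=\int_0^t\frac{dr}{\nu},\qquad m(t)=\int_0^t\alpha\,dr,\qquad Lf=c^2f+(\nu f)_t,
\]
\begin{equation}\label{K}
Kf(t)=\int_0^tK(t,s)f(s)\,ds,\qquad
K(t,s)=\frac{e^{-(m(t)-m(s))}}{\nu(t)\sqrt{\pi(\tau(t)-\tau(s))}} .
\end{equation}
In terms of $\hat f=\nu e^mf$ and of the variable $\tau$, the operator $L$ is $d/d\tau$ and $K$ is Abel's integral of order $1/2$. Therefore, on functions vanishing near $t=0$,
\begin{equation}\label{K2}
K^2f(t)=L^{-1}f(t)=\frac1{\nu(t)}\int_0^te^{-(m(t)-m(s))}f(s)\,ds .
\end{equation}
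Since $\sqrt{t-s}\,K(t,s)$ is smooth for $0\le s\le t\le T$, the operator $K$ maps $\X^0_T$ into itself. We write
\[
\Lambda(t,s)=-\partial_tK(t,s),\qquad G_b(y)=|y|^{-1/2}e^{-b|y|},\qquad \bar K=(\pi\bar\nu)^{-1/2}G_{4\beta}.
\]

\begin{lem}[Monotonicity of the kernel]\label{lem:kernel}
Assume (P), (N) and (H). For $0\le s<t$ and $y=t-s$,
\begin{gather}
|K(t,s)-\bar K(y)|\le C\delta_1G_{3\beta}(y),\qquad C^{-1}G_{5\beta}(y)\le K(t,s)\le CG_{3\beta}(y),\label{Kb}\\
C^{-1}y^{-1}G_{5\beta}(y)\le\Lambda(t,s)\le Cy^{-1}G_{3\beta}(y)\qquad(t\ne T).\label{Lb}
\end{gather}
\end{lem}
\begin{proof}
By (H), $|\log(K(t,s)/\bar K(y))|\le C\delta_1(1+y)$, which gives \eqref{Kb}. Moreover
\[
\frac{\Lambda(t,s)}{K(t,s)}=\alpha(t)+\frac{1}{2\nu(t)(\tau(t)-\tau(s))}+\frac{\nu_t}{\nu}(t).
\]
By Lemma \ref{lem:ux} and $t\ge y$, the last term is at most $C\delta_1(1+1/y)$ in absolute value. So $\Lambda/K$ is comparable with $1+1/y$, and \eqref{Lb} follows.
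\end{proof}

The positivity of $\Lambda$ is the nonlinear version of \eqref{delay}. For $f\in\X^0_T$ we measure the defect in the forward and in the backward law by
\[
\|f\|_\pm:=\bigl\|f_x\pm(Kf)_t\bigr\|_{L^1((0,T)\times\R)} .
\]

\begin{prop}[Maximum principle in $L^1$]\label{prop:max}
Assume (P), (N) and (H). For $f\in\X_T^0$ and either choice of sign,
\[
\sup_{x\in\R}\int_0^T|f(t,x)|\,dt\le\|f\|_\pm,\qquad \sup_{t\le T}\int_\R K|f|(t,x)\,dx\le\|f\|_\pm .
\]
\end{prop}
\begin{proof}
We first discard very short delays. For $0<\eta<1/2$ let $K^\eta(t,s)=K(\max\{t,s+\eta\},s)$. Then
\begin{equation}\label{gen}
(K^\eta f)_t(t)=K(t+\eta,t)f(t)-\int_{0<s<t-\eta}\Lambda(t,s)f(s)\,ds .
\end{equation}
Extending $f$ by zero to negative times, we have
\[
(K-K^\eta)f(t)=\int_0^\eta\bigl[K(t,t-y)-K(t-y+\eta,t-y)\bigr]f(t-y)\,dy .
\]
For $t-s\le1$ the ratio $|(\partial_t+\partial_s)K|/K$ is at most $C\|v_t\|_\infty$. So the time derivative of the last expression is $O(\sqrt\eta)$ in $L^1$, with a constant depending on $w$ and $f$. Hence $\sigma_f^\eta:=f_x\pm(K^\eta f)_t$ satisfies $\|\sigma_f^\eta\|_{L^1}\to\|f\|_\pm$ as $\eta\to0$.

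Multiplying by $\pm\sign f$ and using $\Lambda\ge0$ in \eqref{gen}, we get
\begin{equation}\label{kato}
(K^\eta|f|)_t\pm|f|_x\le|\sigma_f^\eta| .
\end{equation}
We integrate over the product of $(0,T)$ with a half-line, respectively over $(0,t)\times\R$, and let $\eta\to0$.
\end{proof}

\section{BV estimate, stability and time continuity}\label{sec:BV}

Assumptions (P) and (N) hold throughout this section, and (H) is assumed until it is proved in Proposition \ref{prop:BV}. We begin with the two interaction estimates. For a function $W(t,s,x)$ we set
\[
\mathcal I[W]=\int_\R\int_0^T\!\!\int_0^TG_\beta(t-s)\,|W(t,s,x)|\,dt\,ds\,dx .
\]
We write $(f\otimes g)(t,s,x)=f(t,x)g(s,x)$ and $f\wedge g=f\otimes g-g\otimes f$.

\begin{lem}[Waves with opposite directions]\label{lem:opp}
For $f,g\in\X_T^0$ we have $\mathcal I[f\otimes g]\le C\|f\|_+\|g\|_-$.
\end{lem}
\begin{proof}
For an integer $0\le n<T$ and $0\le t\le T-n$, consider the potential
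\[
\mathcal Q(t)=\iint_{x<x'}K^\eta|f|(t+n,x)\;K^\eta|g|(t,x')\,dx\,dx' .
\]
It is non-negative and $\mathcal Q(0)=0$. By \eqref{kato} and Proposition \ref{prop:max},
\[
\mathcal Q'(t)+\int_\R|f(t+n,x)|\,K^\eta|g|(t,x)\,dx\le\|\sigma_f^\eta(t+n)\|_{L^1}\|g\|_-+\|f\|_+\|\sigma_g^\eta(t)\|_{L^1}.
\]
Integrating, letting $\eta\to0$ and using the lower bound in \eqref{Kb}, we find
\[
\int_\R\iint_{n<t-s<n+1}\frac{|f(t,x)||g(s,x)|}{\sqrt{t-s-n}}\,dt\,ds\,dx\le C\|f\|_+\|g\|_- .
\]
Multiplying by $e^{-\beta n}$ and summing over $n$ bounds the region $t>s$. The region $t<s$ is symmetric.
\end{proof}

Two waves with the same direction may travel together forever, so their product is not integrable. Its antisymmetric part is. We prove this by a coupling argument of Doeblin type, see \cite{Lindvall}.

\begin{lem}[Waves with the same direction]\label{lem:same}
For $f,g\in\X^0_T$ we have $\mathcal I[f\wedge g]\le C\|f\|_+\|g\|_+$ and $\mathcal I[f\wedge g]\le C\|f\|_-\|g\|_-$.
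\end{lem}
\begin{proof}
The reflection $x\mapsto-x$ reduces the second bound to the first.

\emph{Step 1: duality.} By \eqref{gen}, the adjoint of $f\mapsto-(K^\eta f)_t$ is
\begin{equation}\label{A}
\A\varphi(s)=\int_{s+\eta}^\infty\Lambda(t,s)\bigl(\varphi(t)-\varphi(s)\bigr)dt=\int_s^\infty K^\eta(t,s)\varphi'(t)\,dt,
\end{equation}
where the second form holds for Lipschitz $\varphi$. It generates a Markov jump process on $[0,\infty)$ with bounded rates and non-decreasing paths, indexed by the label $x$. We call it a walker.

Let $W=f\wedge g$ and $n>0$. Define
\[
\Phi(t,s,x)=\sign W(t,s,x)\,\min\{G_\beta(t-s),\eta^{-1/2}\}
\]
for $t,s\le T$ and $|x|\le n$, and $\Phi=0$ otherwise. Let $\xi,\xi'$ be independent walkers starting from $t,s$ at the label $x$, and put
\[
\Psi(t,s,x)=\E\int_x^\infty\Phi(\xi_y,\xi'_y,y)\,dy,\qquad M=\sup|\Psi|<\infty .
\]
The function $\Psi$ is antisymmetric in $(t,s)$, and it vanishes if $x\ge n$ or $\max\{t,s\}>T$. It solves $-\Psi_x=(\A_t+\A_s)\Psi+\Phi$, where the subscript on $\A$ indicates the variable on which it acts. The function $W$ solves the adjoint equation with source $\sigma^\eta_f\wedge g+f\wedge\sigma_g^\eta$, and it tends to zero as $x\to-\infty$. By Proposition \ref{prop:max},
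\[
\iiint\Phi W=\iiint\Psi\,(\sigma^\eta_f\wedge g+f\wedge\sigma_g^\eta)\le2M\bigl(\|\sigma_f^\eta\|_{L^1}\|g\|_++\|f\|_+\|\sigma_g^\eta\|_{L^1}\bigr).
\]
It is therefore enough to show that $M\le C$ for all $n$ and all small $\eta$. We shall use that, for every bounded stopping label $\zeta\ge x$,
\begin{equation}\label{stop}
\Psi(t,s,x)=\E\int_x^\zeta\Phi(\xi_y,\xi_y',y)\,dy+\E\,\Psi(\xi_\zeta,\xi'_\zeta,\zeta).
\end{equation}

\emph{Step 2: distant walkers.} Let $\psi(d)=e^{-\beta|d|}$ and $d=t-s$. By \eqref{A} and \eqref{Kb},
\[
\frac{(\A_t+\A_s)\psi(t-s)}{\psi(d)}=\int_0^\infty\bar K(y)\frac{\psi'(d+y)-\psi'(d-y)}{\psi(d)}\,dy+O(\delta_1+\sqrt\eta).
\]
As $|d|\to\infty$, the integral tends to $2\beta\int_0^\infty\bar K(y)\sinh(\beta y)\,dy>0$. So there is $R\ge1$, depending only on $\bar K$, such that $(\A_t+\A_s)\psi\ge\psi/C\ge|\Phi|/C$ for $|d|>R$, provided $\delta_1$ and $\eta$ are small.

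For $x<n$ let $\zeta$ be the first label at which $|\xi-\xi'|\le R$, capped at $n$. Since $0\le\psi\le1$, Dynkin's formula gives $\E\int_x^\zeta|\Phi|\,dy\le C$. By \eqref{stop},
\begin{equation}\label{far}
M\le C+\sup_{|t-s|\le R}|\Psi| .
\end{equation}

\emph{Step 3: nearby walkers.} Let $s\le t\le s+R$ and $d=\max\{t-s,2\eta\}$. We call $[t,t+d/2]$ the home of $\xi$ and $[s,s+d/2]$ the home of $\xi'$, and we set $I=[t+d,t+2d]$.

For $\varphi(r)=\min\{2(r-t)_+/d,1\}$, formulas \eqref{A} and \eqref{Kb} give $\A\varphi\le Cd^{-1/2}$. The same holds with $s$ in place of $t$. Hence, with $\ell=\sqrt d/(2C)$, each walker is still at home at the label $x+\ell$ with probability at least $1/2$.

A jump from a home to $I$ has length in $[d/2,3d]\subset[\eta,3R]$. By \eqref{Lb}, its rate has density at least $d^{-3/2}/C$. Consider the label and the landing point of the jump by which a walker leaves its home. Their joint law thus has density at least $d^{-3/2}/(2C)$ on the rectangle $[x,x+\ell]\times I$, whose area is a constant times $d^{3/2}$. So it dominates $q$ times the uniform probability on this rectangle, for a constant $q>0$. Call \emph{tail} the part of a path that starts with this jump, together with its label. By the strong Markov property, the laws of the two tails dominate $q\,\mathfrak m$, for one and the same probability $\mathfrak m$.

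Let $\zeta$ be the first label at which either a walker leaves its home and lands outside $I$, or both have left their homes. We cap it at $x+\ell$. If $d=t-s$, the walkers stay at distance at least $d/2$ before $\zeta$. If $d=2\eta$, we use $|\Phi|\le\eta^{-1/2}$. In both cases $|\Phi|\le(2/d)^{1/2}$ before $\zeta$, so the first term in \eqref{stop} is bounded by $C$.

On the event that both walkers leave their homes for $I$ before $x+\ell$, the label $\zeta$ is the later of the two exit labels. There, $\Psi(\xi_\zeta,\xi'_\zeta,\zeta)$ is an antisymmetric function of the two tails. By independence, the joint law of the tails on this event dominates $q^2\mathfrak m\otimes\mathfrak m$. An antisymmetric function has zero integral against this measure, and the remaining mass is $1-q^2$. We conclude that
\[
|\Psi(t,s,x)|\le C+(1-q^2)M .
\]
Together with \eqref{far}, this gives $M\le C$.
\end{proof}

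We turn to the terms produced by the variable coefficients. For a smooth function $e$ of time, put $\phi=(\nu'/\nu)e$ and $\psi=\nu\alpha'e$, and let $K'[e]$ be the operator with kernel
\begin{equation}\label{Kprime}
K(t,s)\Bigl[-\phi(t)+\frac{1}{2(\tau(t)-\tau(s))}\int_s^t\phi\,d\tau-\int_s^t\psi\,d\tau\Bigr].
\end{equation}
This is the derivative of \eqref{K} with respect to $v$ in the direction $e$. It equals $\partial_xK$ for $e=v_x$, and $(\partial_t+\partial_s)K$ for $e=v_t$. Hence, for $f\in\X_T^0$,
\begin{equation}\label{comm}
(Kf)_x=Kf_x+K'[v_x]f,\qquad (Kf)_t=Kf_t+K'[v_t]f .
\end{equation}
We need to bound $K'[e]f$ in terms of $Kf$ rather than $f$. For $s\in[0,T]$ we introduce the seminorm
\[
[e]_s=|e(s)|+\iint_{s<r<t<T}\Bigl(\frac{|e(t)-e(r)|}{t-s}+\frac{|e(r)|}{\sqrt{t-s}}\Bigr)\frac{e^{-2\beta(t-s)}}{\sqrt{(t-r)(r-s)}}\,dr\,dt .
\]

\begin{lem}[Variation of the kernel]\label{lem:var}
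Fix $x$. Let $e,e_1,e_2,f,f_1,f_2$ be smooth on $[0,T]$, with $f,f_1,f_2$ vanishing near $0$. Then:
\begin{itemize}
\item[(a)] $\displaystyle\int_0^T\bigl|K'[e_1]f_1+K'[e_2]f_2\bigr|\,dt\le C\int_0^T\bigl[\,Kf_1(s)\,e_1+Kf_2(s)\,e_2\,\bigr]_s\,ds$;
\item[(b)] $\displaystyle[Kf]_s\le C\int_0^TG_\beta(s-r')|f(r')|\,dr'$;
\item[(c)] if $|e|\le A$ and $|e'(t)|\le A\bigl(1+t^{-1/2}+\theta^{-1}\mathbf 1_{\{t<\theta\}}\bigr)$ for some $\theta>0$, then $[e]_s\le CA$.
\end{itemize}
\end{lem}
\begin{proof}
(a) We use $\tau$ as time variable and keep the letters $t,r,s$ for its values. If $g=Kf$, then $\hat g(t)=\int_0^t(\pi(t-s))^{-1/2}\hat f(s)\,ds$. For $s<r<t$ let
\[
k_0=\frac{\sqrt{t-r}}{(t-s)\sqrt{r-s}},\qquad k_1=-2\partial_tk_0=\frac{t+s-2r}{(t-s)^2\sqrt{(t-r)(r-s)}} .
\]
We have the elementary identity $\int_{s'}^rk_0\,(s-s')^{-1/2}ds=\pi(t-s')^{-1/2}$. Together with its derivative in $t$, it gives
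\[
\int_0^r\frac{\hat f(s)\,ds}{\sqrt\pi\,(t-s)^{1/2}}=\frac1\pi\int_0^rk_0\,\hat g(s)\,ds,\qquad
\int_0^r\frac{\hat f(s)\,ds}{\sqrt\pi\,(t-s)^{3/2}}=\frac1\pi\int_0^rk_1\,\hat g(s)\,ds .
\]
The bracket in \eqref{Kprime} equals $-\frac12\phi(t)+\frac1{2(t-s)}\int_s^t(\phi(r)-\phi(t))\,dr-\int_s^t\psi(r)\,dr$. By Fubini's theorem,
\[
\widehat{K'[e]f}(t)=-\frac12\phi(t)\hat g(t)+\frac1\pi\iint_{0<s<r<t}\Bigl(\frac{k_1}2\bigl(\phi(r)-\phi(t)\bigr)-k_0\psi(r)\Bigr)\hat g(s)\,ds\,dr .
\]
The right-hand side is a linear function of the product $e(\cdot)g(s)$. So we may add the formulas for $(e_1,f_1)$ and $(e_2,f_2)$ before taking absolute values.

Increments of $\tau$ and of the original time are comparable. Removing the hats produces a factor at most $Ce^{-3\beta(t-s)}$. Both $k_0$ and $(t-s)|k_1|$ are at most $((t-r)(r-s))^{-1/2}$. Finally, by Lemma \ref{lem:ux},
\[
|\phi(r)-\phi(t)|\le C|e(r)-e(t)|+C|e(r)|\sqrt{t-s}.
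\]
Integrating in $t$ proves (a).

(b) By Minkowski's inequality it is enough to show that $[e]_s\le CG_\beta(d)$, where $d=|s-r'|$ and $e=K(\cdot,r')$ is extended by zero on $[0,r']$. Recall that $dr/\sqrt{(t-r)(r-s)}$ has mass $\pi$ on $(s,t)$.

If $r'<s$, Lemma \ref{lem:kernel} gives, for $s\le r<t$,
\[
|e(r)|\le CG_{3\beta}(d),\qquad|e(t)-e(r)|\le CG_{3\beta}(d)\min\Bigl\{\frac{t-s}d,\Bigl(\frac d{r-s}\Bigr)^{1/4}\Bigr\}.
\]
The claim follows, because $\int_0^\infty\min\{y/d,(d/y)^{1/4}\}\,dy/y=5$.

If $r'>s$, only $y=t-r'>0$ contributes. Since $r-s\ge\sqrt{d(r-r')}$ for $r>r'$, we have
\[
\int_s^t\frac{|e(t)|+|e(r)|}{\sqrt{(t-r)(r-s)}}\,dr\le C\bigl(y^{-1/2}+(yd)^{-1/4}\bigr).
\]
Therefore $[e]_s\le Ce^{-\beta d}\int_0^\infty\bigl(y^{-1/2}+(yd)^{-1/4}\bigr)(y+d)^{-1}dy\le CG_\beta(d)$.

(c) With $y=t-s$ we have $|e(t)-e(r)|\le CA\bigl(y+\sqrt y+\min\{1,y/\theta\}\mathbf 1_{\{r-s<\theta\}}\bigr)$. The set $\{r-s<\theta\}$ has mass at most $C\min\{1,\sqrt{\theta/y}\}$ for the above measure. We conclude since $\int_0^\infty\min\{y/\theta,\sqrt{\theta/y}\}\,dy/y=3$.
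\end{proof}

We can now split the flow into waves. The linearization of \eqref{NS} at $w$ is
\begin{equation}\label{lin}
V_t=U_x,\qquad U_t=(LV)_x .
\end{equation}
Fix $0<\theta<\min\{T,1/2\}$. Let $\chi(t)$ be smooth, with $\chi=0$ near $0$, $\chi=1$ on $[\theta,\infty)$ and $0\le\chi'\le2/\theta$. Given a solution $V,U\in\X_T$ of \eqref{lin} and $\kappa\in\{0,1\}$, we define its \emph{forward and backward waves} $z^\pm\in\X^0_T$ by
\begin{equation}\label{waves}
z^\pm=\chi U\pm KQ,\qquad Q=-\chi LV-\kappa\chi'\nu V,
\end{equation}
and we put $S[z]=\|z^+\|_++\|z^-\|_-$. The parameter $\kappa$ only changes the way in which the initial datum enters. By \eqref{K2},
\begin{equation}\label{V}
\chi V=-K^2Q+E=-\tfrac12K(z^+-z^-)+E,\qquad E=(1-\kappa)L^{-1}(\chi'\nu V).
\end{equation}
The remainder $E$ is the part of $V$ that relaxes without propagating. It satisfies
\begin{equation}\label{E}
|E(t)|\le Ce^{-3\beta t}\sup_{[0,\theta]}|V|,\qquad E_t=(1-\kappa)\chi'V-(\alpha+\nu_t/\nu)E .
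\end{equation}

We denote by $a^\pm$ the waves of $(v_t,u_t)$ with $\kappa=1$, and by $b^\pm$ the waves of $(v_x,u_x)$ with $\kappa=0$. Since $Lv_x=u_t$, we have $b^\pm=\chi u_x\mp K(\chi u_t)$. By \eqref{V}, $Ka^\pm=K(\chi u_t)\mp\chi v_t$. Hence
\begin{equation}\label{ab}
b^\pm=\mp Ka^\pm .
\end{equation}
The data are measured by
\[
D_\theta=\int_\R\sup_{t\le\theta}\bigl(|V|+|U-\kappa(\nu V)_x|\bigr)dx,\qquad
A_\theta=\int_\R A(x)\,dx,\qquad A(x)=\sup_{t\le\theta}\bigl(|v_t|+|v_x|+\theta|v_{tt}|+\theta|v_{tx}|\bigr).
\]
Note that $A_\theta\to\TV[w_0]$ as $\theta\to0$.

\begin{prop}[Estimate of the sources]\label{prop:source}
Assume (P), (N) and (H). For every solution $V,U\in\X_T$ of \eqref{lin} and $\kappa\in\{0,1\}$,
\begin{equation}\label{S}
S[z]\le CD_\theta+C\bigl(A_\theta+S[a]+S[b]\bigr)S[z].
\end{equation}
The same holds if all the norms $\|\cdot\|_\pm$ are computed on $(0,T')\times\R$ with $T'\le T$.
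\end{prop}
\begin{proof}
By \eqref{lin} and \eqref{V},
\[
(\chi U)_x=-(K^2Q)_t+E_t-\chi'V,\qquad Q_x=-(\chi U)_t+\chi'\bigl(U-\kappa(\nu V)_x\bigr).
\]
Applying $K$ to the second identity and using \eqref{comm}, we obtain
\begin{equation}\label{eqz}
z^\pm_x\pm(Kz^\pm)_t=E_t-\chi'V\pm K\bigl(\chi'(U-\kappa(\nu V)_x)\bigr)\pm N,\qquad N=K'[v_x]Q+K'[v_t](\chi U).
\end{equation}
By \eqref{E}, \eqref{Kb} and Lemma \ref{lem:ux}, the terms other than $N$ on the right have $L^1$ norm at most $CD_\theta$.

To estimate $N$, let the indices $i,k$ run over $\pm1$, and set
\[
g=KQ=\tfrac12\sum_kk\,z^k,\qquad h=K(\chi U)=\tfrac12\sum_kKz^k .
\]
Lemma \ref{lem:var}(a) gives
\[
\|N\|_{L^1}\le C\int_\R\int_0^T\bigl[\,g(s)v_x+h(s)v_t\,\bigr]_s\,ds\,dx .
\]
By \eqref{V}, applied to $a^\pm$ and to $b^\pm$,
\[
v_t=-\tfrac12\sum_ii\,Ka^i+e_1,\qquad v_x=-\tfrac12\sum_ii\,Kb^i+e_2,
\]
where $e_1=(1-\chi)v_t$ and $e_2=(1-\chi)v_x+L^{-1}(\chi'\nu v_x)$. By \eqref{E}, Lemma \ref{lem:var}(c) applies to $e_1$ and $e_2$ with constant $CA(x)$. By Proposition \ref{prop:max}, $\int_0^T(|g|+|h|)\,ds\le CS[z]$ for every $x$. Using Lemma \ref{lem:var}(b) for the other terms, we arrive at
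\[
\|N\|_{L^1}\le CA_\theta S[z]+C\sum_{i,k}\mathcal I[W^{ik}],\qquad W^{ik}(r,s)=k\,b^i(r)z^k(s)+a^i(r)\,Kz^k(s).
\]

By \eqref{Kb} we have $\int_{s'}^T G_\beta(s-r)K(s,s')\,ds\le CG_\beta(r-s')$. So applying $K$ in the second variable increases $\mathcal I$ at most by a constant factor. For $i\ne k$, Lemma \ref{lem:opp} then gives
\[
\mathcal I[W^{ik}]\le\mathcal I[b^i\otimes z^k]+C\,\mathcal I[a^i\otimes z^k]\le C(S[a]+S[b])S[z].
\]
For $i=k$, relation \eqref{ab} reads $k\,b^k=-Ka^k$ and yields the cancellation
\[
W^{kk}(r,s)=k\,(b^k\wedge z^k)(r,s)+\int_0^sK(s,s')\,(a^k\wedge z^k)(r,s')\,ds' .
\]
Lemma \ref{lem:same} gives the same bound for $\mathcal I[W^{kk}]$, and \eqref{S} is proved. All the operators are causal, so the argument applies on $[0,T']$ as well.
\end{proof}

\begin{prop}[$BV$ estimate]\label{prop:BV}
Assume (P), (N) and (I), with $\delta$ small and $w_0$ regular. Then the solution is global, it satisfies (H) for every $T$, and $\TV[w(t)]\le C\,\TV[w_0]$ for all $t\ge0$.
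\end{prop}
\begin{proof}
Suppose that (H) holds on $[0,T]$, and take $\theta$ so small that $A_\theta\le2\delta$. We have $D_\theta\le CA_\theta$ for both $a^\pm$ and $b^\pm$, because $u_t-(\nu v_t)_x=c^2v_x$ and $u_x=v_t$. Let $S(T')$ denote $S[a]+S[b]$ computed on $(0,T')$. By \eqref{S},
\[
S(T')\le CA_\theta+C\bigl(A_\theta+S(T')\bigr)S(T').
\]
The function $S$ is continuous and $S(0)=0$. For small $\delta$ it follows that
\begin{equation}\label{Sab}
S[a]+S[b]\le CA_\theta .
\end{equation}
By \eqref{V}, \eqref{E} and the second bound in Proposition \ref{prop:max},
\[
\TV[w(t)]=\|v_t(t)\|_{L^1}+\|v_x(t)\|_{L^1}\le CA_\theta\qquad\text{for }\theta\le t\le T .
\]
Letting $\theta\to0$ proves the estimate on $[0,T]$.

Since $w(t,-\infty)=\bar w$, we get $|w-\bar w|\le C\delta\le\delta_1/2$, which improves (H). Moreover $u_x$ stays bounded by Lemma \ref{lem:ux}. Hence the solution can be continued for all times, and (H) never fails.
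\end{proof}

\begin{prop}[$L^1$ stability]\label{prop:stab}
Let $w_0,\widetilde w_0$ be as in Proposition \ref{prop:BV}, with $w_0-\widetilde w_0\in L^1$. Then
\[
\|w(t)-\widetilde w(t)\|_{L^1}\le C\|w_0-\widetilde w_0\|_{L^1}\qquad\text{for all }t\ge0 .
\]
\end{prop}
\begin{proof}
The data on the segment from $w_0$ to $\widetilde w_0$ are regular and satisfy (I). Differentiating along this segment, it is enough to prove that solutions $V,U\in\X_T$ of \eqref{lin} satisfy
\begin{equation}\label{linb}
\|(V,U)(t)\|_{L^1}\le CD_\theta\qquad\text{for }t\le T,
\end{equation}
with $\kappa=0$ and $\theta$ small. Indeed, $D_\theta\to\|(V,U)(0)\|_{L^1}$ as $\theta\to0$.

By \eqref{S} and \eqref{Sab}, $S[z]\le CD_\theta$. Proposition \ref{prop:max}, \eqref{V} and \eqref{E} give $\|V(t)\|_{L^1}+\|K(\chi U)(t)\|_{L^1}\le CD_\theta$. By \eqref{Kb}, the same bound holds for $H=K^2(\chi U)$. Since $\chi U=c^2H+(\nu H)_t$, we deduce that
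\begin{equation}\label{avg}
\Bigl\|\int_{s_0}^{s_0+\ell}U(s)\,ds\Bigr\|_{L^1}\le CD_\theta\qquad\text{for }[s_0,s_0+\ell]\subset[\theta,T],\ \ell\le1 .
\end{equation}
To remove the time average we use the parabolic equation $U_t=(\nu U_x)_x+((c^2+\nu_t)V)_x$.

Fix $t\le T$ and $\varphi_0\in C_c^\infty(\R)$ with $|\varphi_0|\le1$. Solve $\varphi_s+(\nu\varphi_x)_x=0$ backward on $J=[(t-1)_+,t]$, with $\varphi(t)=\varphi_0$. Then $|\varphi|\le1$, and $y=\nu\varphi_x$ satisfies $y_s+\nu y_{xx}=(\nu_t/\nu)y$. We apply Lemma \ref{lem:par} in reversed time, with $A=C$ and $r^2=(t-s)/2$. By Lemma \ref{lem:ux}, the finite quantity $M=\sup_J\sqrt{t-s}\,\|y(s)\|_\infty$ satisfies $M\le\frac{\sqrt2}4M+C+C\delta_1M$. Thus $|\varphi_x(s)|\le C(t-s)^{-1/2}$, and for $s\in J$
\[
\Bigl|\int U(t)\varphi_0\,dx-\int U(s)\varphi(s)\,dx\Bigr|\le CD_\theta\int_J\frac{1+r^{-1/2}}{\sqrt{t-r}}\,dr\le CD_\theta .
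\]
If $t\le1$, we take $s=0$ and obtain \eqref{linb}. If $t>1$, we average over $s\in[s_0,s_0+\ell]$, with $s_0=t-1/2$ and $\ell\le1/4$. On this interval Nash's H\"older estimate \cite{Nash} gives $|\varphi(s)-\varphi(s_0)|\le C\ell^\mu$ for some $\mu>0$. By \eqref{avg},
\[
\|U(t)\|_{L^1}\le C\ell^{-1}D_\theta+C\ell^\mu\sup_{s\le T}\|U(s)\|_{L^1}.
\]
Choosing $C\ell^\mu\le1/2$ completes the proof of \eqref{linb}.
\end{proof}

We now return to an arbitrary $\varepsilon>0$. As in \cite{DFS}, continuity in time is obtained by interpolating between $BV$ and a weak norm.

\begin{prop}[Time continuity]\label{prop:time}
Let $w_0$ be as in Proposition \ref{prop:BV}. The solution of \eqref{NS} satisfies
\[
\|w(t)-w(s)\|_{L^1}\le C\,\TV[w_0]\bigl(|t-s|+\sqrt{\varepsilon|t-s|}\bigr)\qquad\text{for all }t,s\ge0 .
\]
\end{prop}
\begin{proof}
For $v$ this follows from $v_t=u_x$. Let $u^r$ be a mollification of $u$ in space at scale $r$. By Proposition \ref{prop:BV} and \eqref{NS}, $\|u-u^r\|_{L^1}\le Cr\TV[w_0]$ and $\|u_t^r\|_{L^1}\le C(1+\varepsilon/r)\TV[w_0]$. We choose $r=\sqrt{\varepsilon|t-s|}$.
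\end{proof}

\section{Statement and proof of the main result}\label{sec:main}

We first specify the notion of solution for the limit problem. Near $\bar w$, the energy $\mathcal E(w)=u^2/2-\int_{\bar v}^vp$ is a strictly convex entropy of \eqref{Euler}, with flux $p(v)u$.

\begin{definition}\label{def}
A function $w$ with values near $\bar w$ is an \emph{entropy solution} of \eqref{Euler} with datum $w_0$ if the map $t\mapsto w(t)-w_0$ is Lipschitz into $L^1(\R)$ and vanishes at $t=0$, and if \eqref{Euler} and the inequality $\mathcal E(w)_t+(p(v)u)_x\le0$ hold in the sense of distributions.
\end{definition}

The following is the uniqueness theorem of Bressan and Guerra \cite{BG}, specialized to \eqref{Euler}.

\begin{thm}\label{thm:BG}
Assume (P) and $p''(\bar v)\ne0$. There is $\delta_2>0$ such that every entropy solution with $w_0-\bar w\in L^1$ and $\sup_t\TV[w(t)]\le\delta_2$ coincides with the trajectory from $w_0$ of the semigroup generated by \eqref{Euler}. In particular, there is at most one such solution.
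\end{thm}

We can now collect our results.

\begin{thm}\label{thm:main}
Assume (P) and (N). There are $\delta,C>0$ such that, for every $\varepsilon>0$ and every datum satisfying (I), system \eqref{NS} has a global distributional solution $w^\varepsilon$. It is the smooth solution if $w_0$ is regular, and in general it is the limit of the smooth solutions with mollified data. For all $t,s\ge0$:
\begin{itemize}
\item[(i)] $\TV[w^\varepsilon(t)]\le C\,\TV[w_0]$;
\item[(ii)] $\|w^\varepsilon(t)-\widetilde w^\varepsilon(t)\|_{L^1}\le C\|w_0-\widetilde w_0\|_{L^1}$ for any two data satisfying (I);
\item[(iii)] $\|w^\varepsilon(t)-w^\varepsilon(s)\|_{L^1}\le C\,\TV[w_0]\bigl(|t-s|+\sqrt{\varepsilon|t-s|}\bigr)$.
\end{itemize}
Every sequence $\varepsilon\to0$ has a subsequence along which $w^\varepsilon$ converges in $C([0,T];L^1_{loc}(\R))$, for all $T$, to an entropy solution of \eqref{Euler} satisfying (i). If $p''(\bar v)\ne0$ and $w_0-\bar w\in L^1$, the whole family converges to the unique solution of Theorem \ref{thm:BG}.
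\end{thm}
\begin{proof}
For regular data, (i)--(iii) follow from Propositions \ref{prop:BV}, \ref{prop:stab} and \ref{prop:time} by scaling.

For a general datum, let $w_0^n$ be its mollification at scale $1/n$. It is regular, it satisfies (I), and $\|w_0^n-w_0\|_{L^1}\le C\delta/n$. By (ii), the corresponding solutions $w^{\varepsilon,n}$ have a limit $w^\varepsilon$ with $\sup_t\|w^{\varepsilon,n}(t)-w^\varepsilon(t)\|_{L^1}\to0$. Estimates (i)--(iii) pass to this limit. By Lemma \ref{lem:ux},
\[
|u_x^{\varepsilon,n}|\le C\bigl(\varepsilon^{-1}+(\varepsilon t)^{-1/2}\bigr).
\]
So $u_x^{\varepsilon,n}\rightharpoonup u_x^\varepsilon$ weakly in $L^1_{loc}$, while $\nu(v^{\varepsilon,n})$ is bounded and converges in measure. Hence $w^\varepsilon$ solves \eqref{NS}.

The smooth solutions satisfy $\mathcal E(w)_t+(pu)_x=\varepsilon(\nu uu_x)_x-\varepsilon\nu u_x^2$. Using (i) and letting $n\to\infty$, we obtain
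\[
\iint\bigl(\mathcal E(w^\varepsilon)\varphi_t+p(v^\varepsilon)u^\varepsilon\varphi_x\bigr)\,dx\,dt\ge-C\varepsilon\int_0^\infty\|\varphi_x(t)\|_\infty\,dt
\]
for every non-negative $\varphi\in C_c^\infty((0,\infty)\times\R)$. For the same reason, the viscous term in \eqref{NS} is $O(\varepsilon)$ in the sense of distributions.

By (i), (iii) and the theorems of Helly and Arzel\`a--Ascoli, every sequence $\varepsilon\to0$ has a subsequence converging in $C([0,T];L^1_{loc})$ for all $T$. The limit satisfies (i), and by (iii) it is Lipschitz in time and attains the datum. It is therefore an entropy solution. Finally, we choose $\delta$ so that $C\delta\le\delta_2$. Under the additional assumptions, Theorem \ref{thm:BG} identifies every limit point, and the whole family converges.
\end{proof}

\begin{rem}
At each time, the mass coordinate and the Eulerian position are related by an increasing bi-Lipschitz map. Hence (i) also bounds the total variation of the density $1/v$ and of the velocity in Eulerian coordinates.
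\end{rem}

\begin{rem}
The proof uses the explicit formula \eqref{K}. It does not cover heat-conducting gases or general viscosity matrices. Without the two additional assumptions at the end of Theorem \ref{thm:main}, we have proved the uniform estimates and the convergence of subsequences, but not the uniqueness of the limit.
\end{rem}

\end{document}
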